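\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Quasiperiodic ground states of the Falicov--Kimball model]{Quasiperiodic ground states and a complete devil's staircase in the Falicov--Kimball model in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Falicov--Kimball model describes immobile ions on $\ZZ^d$ which interact only through a gas of itinerant electrons. Its ground states have long been expected to form a devil's staircase. In 2001 K.~Haller and T.~Kennedy proved that for $d=2$ the neutral ground states of rational density between $1/3$ and $2/5$ consist of evenly spread diagonal stripes, provided that the coupling exceeds a threshold depending on the denominator of the density. We determine the translation-invariant neutral ground states at \emph{fixed} large coupling, in every dimension $d\geq2$ and at every density $\rho\in[1/3,2/3]$. They are generated by the configurations
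\[
w(x)=\lfloor(x_1+\cdots+x_d+1)\rho+\varphi\rfloor-\lfloor(x_1+\cdots+x_d)\rho+\varphi\rfloor
\]
and their reflections. In this range the density is a complete devil's staircase as a function of the chemical potential, and we give a formula for the chemical potential at which the ions form a Fibonacci quasicrystal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda=(\ZZ/L\ZZ)^d$, and let $w\in\{0,1\}^\Lambda$ mark the positions of $N$ immobile ions. In the \emph{Falicov--Kimball model} \cite{FK}, spinless electrons hop between neighbouring sites and are attracted to the ions with strength $U>0$. Each electron is governed by the matrix
\[
h_w=-\mathsf A-Uw,
\]
where $\mathsf A$ is the adjacency matrix of $\Lambda$ and $w$ acts by multiplication. The model is \emph{neutral} if the number of electrons is also $N$. Their least energy is then the sum $E(w)$ of the $N$ lowest eigenvalues of $h_w$, and the ground state problem asks which arrangements of the ions minimise $E$. Any order among the ions must be produced by the electrons, and for this reason T.~Kennedy and E.~H.~Lieb \cite{KL} proposed the model as a simple setting in which to study crystallisation. Surveys may be found in \cite{Gr,GU}.

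At density $1/2$ the minimisers are the two chessboards \cite{BS,KL}. At other densities the rigorous results concern large $U$. For $d=1$, P.~Lemberger \cite{Le} showed that at density $p/q$ the ions are spread as evenly as possible once $U$ exceeds a bound which grows with $q$. For $d=2$, several periodic phases were found in \cite{GJL,Ke1}, and Kennedy \cite{Ke1} proved under mild assumptions that between the densities $1/4$ and $1/2$ the ions fill parallel lattice lines. He later found phase separation between $1/5$ and $1/4$, and asked whether there are instead intervals of densities with evenly spread periodic ground states \cite{Ke2}. The closest result to ours is due to K.~Haller and Kennedy \cite{HK}: for $d=2$, rational density in $[1/3,2/5]$, and $U$ above a threshold depending on the denominator, the ground state is Lemberger's pattern extended along the diagonals.

These theorems suggest a devil's staircase with a step at every rational density, and a non-rigorous argument for one was given for $d=1$ in \cite{MHY}. At any fixed $U$, however, they are compatible with there being only finitely many phases, as is observed for the chain in \cite{GU}. A proof of the staircase is one of the open problems listed by C.~Gruber \cite{Gr}. Here we give such a proof in every dimension $d\geq2$, for densities between $1/3$ and $2/3$.

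For $U>4d$ there is a continuous function $\Phi$ on $\Omega:=\{0,1\}^{\ZZ^d}$, recalled in Section~\ref{s2}, such that
\begin{equation}\label{thermo}
E(w)+UN=\sum_{x\in\Lambda}\Phi(T^xw)+o(L^d)
\end{equation}
uniformly in $w$. Here $T^x$ denotes translation and $w$ is extended periodically. A \emph{state} is a translation-invariant Borel probability measure $\nu$ on $\Omega$. Its energy and density are $e(\nu):=\int\Phi\,d\nu$ and $\rho(\nu):=\int w(0)\,d\nu$. A \emph{ground state of density $\rho$} is a minimiser of $e$ among the states of that density. Given $\rho\in[0,1]$ and $\sigma\in\{\pm1\}^d$ with $\sigma_1=1$, let $\nu_{\rho,\sigma}$ be the law of
\[
w(x)=\lfloor(\sigma\cdot x+1)\rho+\varphi\rfloor-\lfloor(\sigma\cdot x)\rho+\varphi\rfloor
\]
when $\varphi$ is uniformly distributed in $[0,1)$.

\begin{theorem}\label{main}
For every $d\geq2$ there exists $U_0(d)$ such that, for all $U\geq U_0(d)$ and all $\rho\in[\frac13,\frac23]$, the ground states of density $\rho$ are precisely the convex combinations of the states $\nu_{\rho,\sigma}$.
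\end{theorem}

In particular, at irrational density no periodic configuration, and no mixture of periodic configurations, is a ground state. Even for $d=2$ and rational $\rho$ the theorem extends \cite{HK}, both through the uniform threshold and through the densities between $2/5$ and $1/2$. For $d\geq3$ we know of no earlier determination of the ground states at any density in $[\frac13,\frac23]$ other than $\frac12$. The interval $[\frac13,\frac23]$ cannot be enlarged; see Remark~\ref{sharp}.

\begin{theorem}\label{stair}
Let $d\geq2$ and $U\geq U_0(d)$. There exist $\mu_1=2d/U+O(U^{-3})$ and a continuous non-decreasing surjection $\fr\colon(-\mu_1,\mu_1)\to(\frac13,\frac23)$ such that the minimisers of $e(\nu)-\mu\rho(\nu)$ over all states are the ground states of density $\fr(\mu)$. Moreover:
\begin{enumerate}[(i)]
\item The set $\fr^{-1}(\rho)$ is an interval of positive length if $\rho$ is rational, and a point if $\rho$ is irrational.
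\item The set of $\mu$ for which $\fr(\mu)$ is irrational has Hausdorff dimension zero.
\item Let $F_1=F_2=1,F_3=2,\ldots$ be the Fibonacci numbers, and let $\cE_n:=F_n\,e(\nu_{F_{n-2}/F_n,\sigma})$ be the energy per period of the stripes of density $F_{n-2}/F_n$. Then the unique solution of $\fr(\mu_*)=(3-\sqrt5)/2$ is
\[
\mu_*=\lim_{n\to\infty}(-1)^n\left(F_n\cE_{n+1}-F_{n+1}\cE_n\right).
\]
\end{enumerate}
\end{theorem}

The idea of the proof comes from the explicit counterexample to the finiteness conjecture of K.~G.~Hare, I.~D.~Morris, N.~Sidorov and J.~Theys \cite{HMST}. Building on \cite{BTV}, they show that the trace of an unbalanced product of two particular matrices increases when a suitable block of the product is reversed. The optimal products are therefore balanced, their growth rate is a concave function of the ratio of the two factors, and its derivative can be computed along the Fibonacci convergents. We express the energy of a striped configuration through traces of products of $2\times2$ transfer matrices and perform the same reversal.

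Two new difficulties arise. First, our matrices are complex, so that the effect of a reversal is an oscillatory integral. We determine its sign, at all length scales simultaneously, by integrating through a saddle point. Secondly, the stripes must be compared with arbitrary $d$-dimensional configurations. For this we show that the fourth-order energy counts three kinds of local defect, and that all higher orders together cannot pay for a defect.

\section{Notation and statement of technical results}\label{s2}

Throughout, $d\geq2$ is fixed and $U\geq8d$. The letter $C$ and the notation $O(\cdot)$ refer to constants which depend only on $d$. Put $c_k(m):=(-1)^m\binom{k-2}{m-1}$ for $0<m<k$, and $c_k(0)=c_k(k):=0$. Define
\begin{equation}\label{Phi}
\Phi:=\sum_{k\geq1}U^{1-2k}\Phi_k,\qquad \Phi_k(w):=\frac1{2k}\sum c_{2k}(m),
\end{equation}
where the last sum runs over the closed nearest-neighbour walks $(x_1,\ldots,x_{2k})$ in $\ZZ^d$ with $x_1=0$, and $m$ is the number of indices $i$ with $w(x_i)=0$. The function $\Phi_k$ is bounded by $(4d)^{2k}$ and depends only on the sites with $|x|_1\leq k$. It is invariant under reflections of the coordinates and under $w\mapsto1-w$.

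A \emph{defect} of $w\in\Omega$ is one of the following: two adjacent occupied sites; three consecutive empty sites on a line parallel to an axis; or four empty sites forming a unit square. We write $D_1(\nu)$, $D_2(\nu)$, $D_3(\nu)$ for the expected numbers per site of these three kinds of defect, and $D(\nu)$ for their sum.

For $\xi\in\{0,1\}^\ZZ$ put $\xi^\sharp(x):=\xi(x_1+\cdots+x_d)$. Let $X$ be the set of sequences containing neither $11$ nor $000$. If $\xi\in X$ then $\xi^\sharp$ has no defects. Let $\cW$ be the set of nonempty concatenations of the words $01$ and $001$. A word $\omega$ has length $|\omega|$, contains $|\omega|_1$ ones, and has density $\varsigma(\omega):=|\omega|_1/|\omega|$. We write $\lambda[\omega]$ for the shift-invariant measure on the orbit of the periodic sequence $\omega^\infty$, and
\[
\cE(\omega):=|\omega|\int\Phi(\xi^\sharp)\,d\lambda[\omega](\xi)
\]
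for the energy per period of the corresponding stripes.

Let $\lambda_\rho$ be the law of $(\lfloor(n+1)\rho+\varphi\rfloor-\lfloor n\rho+\varphi\rfloor)_{n\in\ZZ}$. This measure is ergodic, depends continuously on $\rho$ in the weak-* topology, and is carried by $X$ when $\frac13\leq\rho\leq\frac12$. Exchanging $0$ and $1$ takes $\lambda_\rho$ to $\lambda_{1-\rho}$. We set
\[
S(\rho):=\int\Phi(\xi^\sharp)\,d\lambda_\rho(\xi)=e(\nu_{\rho,\sigma}),
\]
and denote the one-sided derivatives of $S$ by $S'_\pm$. Both theorems of the introduction will be deduced from the following result together with estimates on $S'_\pm$.

\begin{theorem}\label{technical}
If $U$ is sufficiently large in terms of $d$, then $S$ is continuous and strictly convex on $[\frac13,\frac12]$, with finite derivatives at the endpoints. For every $\mu\in[S'_+(\frac13),S'_-(\frac12)]$ and every state $\nu$,
\begin{equation}\label{stability}
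e(\nu)-\mu\rho(\nu)\geq\min_{1/3\leq\rho\leq1/2}\big(S(\rho)-\mu\rho\big)+\frac{D(\nu)}{2U^3}.
\end{equation}
If $D(\nu)=0$, then $\rho(\nu)\in[\frac13,\frac12]$ and $e(\nu)\geq S(\rho(\nu))$, with equality if and only if $\nu$ is a convex combination of the states $\nu_{\rho(\nu),\sigma}$.
\end{theorem}

\begin{remark}
Evenly spread ground states and devil's staircases are classical for chains with a convex \emph{pair} interaction \cite{BB,Hu}. That theory does not apply here, since \eqref{Phi} contains many-body terms of every order and of both signs.
\end{remark}

Section~\ref{s3} treats the energy and the geometry of configurations with few defects, and Section~\ref{s4} contains the combinatorics of words. In Section~\ref{s5} we prove that a reversal lowers the energy, and in Section~\ref{s6} we analyse $S$. Theorem~\ref{technical} is proved in Section~\ref{s7}, and Theorems~\ref{main} and~\ref{stair} in Section~\ref{s8}. Section~\ref{s9} lists some open questions.

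\section{General properties of the energy and of defects}\label{s3}

We start from the standard expansion of the energy; see \cite{GJL} and \cite[\S2.2]{GU}. We include the proof because we need to allow complex hopping amplitudes.

\begin{lemma}\label{expansion}
Let $\mathsf A$ be a Hermitian matrix with zero diagonal, let $w$ be a diagonal matrix of zeros and ones with trace $N$, and let $U>2\|\mathsf A\|$. Then the sum of the $N$ lowest eigenvalues of $-\mathsf A-Uw$ equals
\[
-UN+\sum_{k\geq2}\frac{(-1)^k}{kU^{k-1}}\sum_{x_1,\ldots,x_k}\mathsf A_{x_1x_2}\cdots\mathsf A_{x_kx_1}\,c_k(m),
\]
where $m$ is the number of indices $i$ with $w(x_i)=0$.
\end{lemma}

\begin{proof}
The circle $|z+U|=U/2$ encloses exactly the $N$ lowest eigenvalues, both of $-\mathsf A-Uw$ and of $-Uw$. On this circle $\|\mathsf A(z+Uw)^{-1}\|<1$. By the argument principle and an integration by parts, the two sums of eigenvalues differ by
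\[
-\frac1{2\pi i}\oint\log\det\big(I+\mathsf A(z+Uw)^{-1}\big)\,dz=\sum_{k\geq2}\frac{(-1)^k}{k}\,\frac1{2\pi i}\oint\tr\big(\mathsf A(z+Uw)^{-1}\big)^k\,dz.
\]
The residue of $z^{-m}(z+U)^{m-k}$ at $-U$ is $c_k(m)U^{1-k}$.
\end{proof}

Closed walks on the torus of length less than $L$ lift to closed walks in $\ZZ^d$, so the lemma implies \eqref{thermo}.

For $d=2$ the fourth-order energy and its minimisers were studied in \cite{GJL,Ke1}. The next two lemmas give a form of that analysis which holds in all dimensions. Put
\[
\Psi:=\sum_{k\geq3}U^{1-2k}\Phi_k,\qquad e_0:=-\frac{8d^2-4d}{U^3},\qquad\mu_0:=-\frac{2d}U+\frac{28d^2-14d}{U^3}.
\]

\begin{lemma}\label{fourth}
Every state $\nu$ satisfies
\[
e(\nu)=e_0+\mu_0\rho(\nu)+\frac{2D_1(\nu)}U+\frac{4D_2(\nu)+16D_3(\nu)+O(D_1(\nu))}{U^3}+\int\Psi\,d\nu.
\]
\end{lemma}

\begin{proof}
We omit $\nu$ from the notation. Since $c_2(1)=-1$, the integral of $-\Phi_1$ is the number per site of bonds with exactly one occupied end, which is $2d\rho-2D_1$.

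Next consider a closed walk of length four and write $w_i=w(x_i)$. We have $c_4(3)=-1$ and $c_4(2)=2$. So unless the walk uses a bond with two occupied ends, its weight is
\[
-(w_1+w_2+w_3+w_4)+4(w_1w_3+w_2w_4).
\]
Let $n(y)$ be the number of two-step walks from $0$ to $y$. It is $2d$ for $y=0$, one for $y=\pm2e_i$, two for $y=\pm e_i\pm e_j$ with $i\neq j$, and zero otherwise. Thus $\sum_yn(y)^2=12d^2-6d$. Let $P$ and $P'$ be the numbers per site of unordered pairs of ions which differ by a vector of the form $\pm2e_i$ and $\pm e_i\pm e_j$ respectively. By translation invariance,
\begin{equation}\label{Phi2}
\begin{split}
\int\Phi_2\,d\nu&=-(12d^2-6d)\rho+2\sum_yn(y)^2\int w(0)w(y)\,d\nu+O(D_1)\\
&=(6d-4d^2)\rho+4P+16P'+O(D_1).
\end{split}
\end{equation}
Inclusion and exclusion give
\[
D_2=d(1-3\rho)+P+O(D_1),\qquad D_3=\binom d2(1-4\rho)+P'+O(D_1).
\]
Eliminating $P$ and $P'$ proves the lemma.
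\end{proof}

Write $B_R:=[-R,R]^d\cap\ZZ^d$, and call the sequence $\xi_w(n):=w(ne_1)$ the \emph{row} of $w$.

\begin{lemma}\label{rigid}
Let $n\geq0$ and $R_n:=d(n+1)+3$. If $w$ has no defect inside $B_{R_n}$, then there is $\sigma\in\{\pm1\}^d$ with $\sigma_1=1$ such that $w(y)=\xi_w(\sigma\cdot y)$ whenever $|y|_1\leq n$.
\end{lemma}

\begin{proof}
Put $r=n+1$ and $B=B_{dr+1}$. A \emph{wall site} is an empty site with an empty neighbour. Let $a\in B$ be a wall site and let $b=a+\varepsilon e_i$ be an empty neighbour. Then $a-\varepsilon e_i$ and $b+\varepsilon e_i$ are occupied. For $j\neq i$, exactly one of $a+e_j,b+e_j$ is occupied, and exactly one of $a-e_j,b-e_j$ is occupied. Each of $a$ and $b$ has at least one occupied neighbour along the $j$-th axis. Hence each has exactly one, and these lie on opposite sides.

It follows that $a$ has a \emph{sign} $\sigma\in\{\pm1\}^d$: for all $j$ the site $a+\sigma_je_j$ is empty and $a-\sigma_je_j$ is occupied. Furthermore, every empty neighbour of $a$ is a wall site of sign $-\sigma$.

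We claim that for $x\in B$,
\begin{equation}\label{wall}
w(x)=0\ \text{ if }\ \sigma\cdot(x-a)\in\{0,1\},\qquad w(x)=1\ \text{ if }\ \sigma\cdot(x-a)=-1.
\end{equation}
Indeed, a shortest path from $a$ to $x$ consists of up steps $\sigma_je_j$ and down steps $-\sigma_je_j$, and it stays in $B$ however these are ordered. Take up and down steps alternately, beginning with an up step and leaving any unpaired step to the end. The path then visits wall sites of signs $\sigma,-\sigma,\sigma,\ldots$, except that an unpaired down step lands on an ion. This proves \eqref{wall}.

Suppose that $a,a'\in B_r$ are wall sites with signs $\sigma$ and $\sigma'\neq\pm\sigma$. Choose $i,j$ with $\sigma'_i=\sigma_i$ and $\sigma'_j=-\sigma_j$. Let $m'=\sigma'\cdot a'-1$, and let $m\in\{\sigma\cdot a,\sigma\cdot a+1\}$ have the same parity as $m'$. The point
\[
x=\tfrac12(m+m')\sigma_ie_i+\tfrac12(m-m')\sigma_je_j
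\]
lies in $B$ and satisfies $\sigma\cdot x=m$ and $\sigma'\cdot x=m'$. By \eqref{wall} it is both empty and occupied, which is absurd. So there is $\sigma$ with $\sigma_1=1$ such that all wall sites in $B_r$ have sign $\pm\sigma$.

Now $w(x+\sigma_je_j)$ is independent of $j$ for every $x\in B_r$. This holds if $x$ is occupied, if $x$ is a wall site, and if all neighbours of the empty site $x$ are occupied. Consequently, on $\{|y|_1\leq n\}$ the value of $w$ is unchanged by the moves $y\mapsto y\pm(e_1-\sigma_je_j)$. These moves preserve $\sigma\cdot y$, and they take $y$ to $(\sigma\cdot y)e_1$ without increasing $|y|_1$.
\end{proof}

The next lemma bounds what a small interaction of infinite range can gain from defects. Its proof uses no information about which stripes are optimal.

\begin{lemma}\label{compare}
Let $G\colon\Omega\to[-K,K]$ be invariant under reflections of the coordinates. Suppose that for every $n\geq0$ we have $|G(w)-G(w')|\leq K2^{-n}$ whenever $w$ and $w'$ agree on $\{|x|_1\leq n\}$. Put $g(\xi):=G(\xi^\sharp)$ and $g_*:=\inf_{\omega\in\cW}\int g\,d\lambda[\omega]$. Then every state $\nu$ satisfies
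\[
\int G\,d\nu\geq g_*-CKD(\nu).
\]
\end{lemma}

\begin{proof}
If $w$ has no defect inside $B_{R_n}$, then $|G(w)-g(\xi_w)|\leq K2^{-n}$ by Lemma~\ref{rigid} and reflection invariance. Considering the first $n$ for which there is such a defect, we obtain
\begin{equation}\label{torow}
\int|G(w)-g(\xi_w)|\,d\nu\leq2K\sum_{n\geq0}2^{-n}(2R_n+1)^dD(\nu)\leq CKD(\nu).
\end{equation}

Now let $\xi$ be any sequence, and let $b$ be the number of occurrences of $11$ and $000$ in $\xi(1)\cdots\xi(n)$. Cut this word after each $1$. The pieces other than $01$ and $001$ have total length at most $4b+3$. The remaining pieces therefore form at most $4b+4$ maximal stretches, each of which is a word $\omega\in\cW$. By comparison with $\omega^\infty$, the sum of $g(T^i\xi)$ over the positions $i$ of such a stretch is at least $|\omega|g_*-4K$. Every other position contributes at least $g_*-2K$. Hence
\[
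\sum_{i=1}^ng(T^i\xi)\geq ng_*-CK(b+1).
\]
For $\xi=\xi_w$ the expectation of $b$ is at most $nD(\nu)$. Integrating, dividing by $n$ and letting $n\to\infty$ gives $\int g(\xi_w)\,d\nu\geq g_*-CKD(\nu)$. Together with \eqref{torow} this proves the lemma.
\end{proof}

\section{General properties of Christoffel words}\label{s4}

Let $\cP$ be the smallest set of pairs of words which contains $(001,01)$ and which contains $(u,uv)$ and $(uv,v)$ whenever it contains $(u,v)$. This is a branch of the Christoffel tree, and we call the words which occur in it \emph{Christoffel words}. The following facts come from the correspondence between that tree and the Stern--Brocot tree; see \cite[Part I]{BLRS}.

\begin{lemma}\label{christoffel}
\begin{enumerate}[(i)]
\item If $(u,v)\in\cP$ then $\varsigma(v)-\varsigma(u)=1/(|u||v|)$. Every rational number in $(\frac13,\frac12)$ equals $\varsigma(uv)$ for exactly one $(u,v)\in\cP$.
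\item Every Christoffel word $s$ satisfies $\lambda[s]=\lambda_{\varsigma(s)}$.
\item For $Q\geq3$ there are at most $Q^2$ pairs $(u,v)\in\cP$ with $|u|,|v|\leq Q<|uv|$, and their intervals $[\varsigma(u),\varsigma(v)]$ cover $[\frac13,\frac12]$.
\end{enumerate}
\end{lemma}

From now on words are regarded up to cyclic permutation. An \emph{exchange at} $(u,v)\in\cP$ is a replacement of
\begin{equation}\label{exchange}
\omega=u(uv)^kvz\qquad\text{by}\qquad\omega'=u(vu)^kvz,
\end{equation}
where $k\geq1$ and $z$ is a possibly empty word in the blocks $u,v$. This is the block reversal of \cite{BTV,HMST}, applied to blocks instead of letters. It preserves length and density, and it reduces the number of adjacent blocks $uu$, and the number of adjacent blocks $vv$, by exactly one each.

\begin{lemma}\label{algorithm}
\begin{enumerate}[(i)]
\item An exchange at $(u,v)$ can be applied to any cyclic word in the blocks $u,v$ which contains both $uu$ and $vv$.
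\item An exchange alters the number of cyclic occurrences of any word of length $\ell$ by at most $3\ell$.
\item Every $\omega\in\cW$ can be turned into a power of a Christoffel word by finitely many exchanges. For each $Q$, some initial part of this sequence uses only pairs with $|uv|<Q$ and leads either to a power of a Christoffel word, or to a word in the blocks of a pair with $|uv|\geq Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Choose an occurrence of $uu$ followed by an occurrence of $vv$, with no other repetition of a block between them. They bound a factor $u(uv)^kv$.

(ii). Since $u(vu)^k=(uv)^ku$, we obtain $\omega'$ by cutting the cycle $\omega$ into three pieces and reordering them.

(iii). Begin with the pair $(001,01)$. At the pair $(u,v)$, perform exchanges until $uu$ or $vv$ is absent, and stop if only one kind of block occurs. Otherwise, if $vv$ is absent then each $v$ is preceded by $u$, and we regroup the word into the blocks $(u,uv)$. If $uu$ is absent we regroup it into the blocks $(uv,v)$. Each regrouping reduces the number of blocks, so the procedure ends. For the last assertion, interrupt it when $|uv|\geq Q$ for the first time.
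\end{proof}

\section{Relationships between exchanges and the energy of stripes}\label{s5}

The aim of this section is to show that every exchange lowers $\cE$, by an amount which is determined up to a constant factor by the pair $(u,v)$. We first consider a chain with coupling $V\geq48$. Define
\[
M_0:=\begin{pmatrix}p&-1\\1&0\end{pmatrix},\qquad M_1:=\begin{pmatrix}V-p&1\\-1&0\end{pmatrix},
\]
and for a word $\omega$ of length $L\geq2$ put $M(\omega):=M_{\omega_1}\cdots M_{\omega_L}$ and $\tau_\omega(p):=\tr M(\omega)$. Let $H_\omega$ be the $L\times L$ Hermitian matrix given by
\[
(H_\omega\psi)_n=-\psi_{n+1}-\psi_{n-1}-V\omega_n\psi_n,\qquad\psi_{n+L}=i\psi_n,
\]
and let $E_V(\omega)$ be the sum of its $|\omega|_1$ lowest eigenvalues. For a boundary phase $e^{i\vartheta}$, the characteristic polynomial of a periodic Jacobi matrix is the trace of the transfer matrix minus $2\cos\vartheta$; see \cite[Ch.~7]{Te}. Our phase is $i$, and $M_1$ is minus the usual transfer matrix, so
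\[
\det(p+H_\omega)=(-1)^{|\omega|_1}\tau_\omega(p).
\]
Thus $\tau_\omega$ has only real roots. Of these, $|\omega|_1$ lie in $[V-2,V+2]$ and the others lie in $[-2,2]$.

Fix $(u,v)\in\cP$, and let $c$ be the critical point of $\tau_{uv}$ which lies between these two groups of roots. Put $\varsigma=\varsigma(uv)\in[\frac13,\frac12]$. The reciprocal distances from $c$ to the roots have the same sum over each group. Therefore
\[
\varsigma(c-2)\leq(1-\varsigma)(V+2-c),\qquad(1-\varsigma)(V-2-c)\leq\varsigma(c+2),
\]
which says that $|c-(1-\varsigma)V|\leq2$. So $c$ is at distance at least $V/3-4\geq V/4$ from both intervals. For every word $\omega$ with $|\omega|\geq2$ and every $\eta\in\RR$ this gives
\begin{equation}\label{large}
|\tau_\omega(c+i\eta)|\geq\big((V/4)^2+\eta^2\big)^{|\omega|/2}.
\end{equation}

\begin{lemma}\label{pointwise}
Let $\omega$ and $\omega'$ be as in \eqref{exchange}. If $V$ exceeds an absolute constant, then on the line $\re p=c$,
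\[
\frac{\tau_{\omega'}}{\tau_\omega}=1+\frac{V^2}{\tau_{uv}^2}\big(1+O(V^{-4})\big),
\]
where the implied constant is absolute.
\end{lemma}

\begin{proof}
Put $A=M(u)$ and $B=M(v)$. We have
\begin{equation}\label{fricke}
\det(AB-BA)=-V^2.
\end{equation}
Indeed $M_0M_1-M_1M_0=V\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and passing from $(A,B)$ to $(A,AB)$ or $(AB,B)$ multiplies the commutator by a matrix of determinant one. (This is the invariant familiar from Sturmian Hamiltonians \cite{BIST}.)

By \eqref{large}, the matrices $A$ and $B$ have eigenvalues $a$ and $b$ of modulus greater than one which vary continuously along the line. Put $\alpha=a^{-2}$ and $\beta=b^{-2}$. Since $|u|,|v|\geq2$ and $|uv|\geq5$, we have $\alpha,\beta=O(V^{-4})$ and $\alpha\beta=O(V^{-10})$. By \eqref{fricke}, $A$ and $B$ have no common eigenvector. In a suitably scaled basis consisting of an eigenvector of $A$ for $a$ and an eigenvector of $B$ for $b^{-1}$, we therefore have $A=a\hat A$ and $B=b\hat B$ with
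\[
\hat A=\begin{pmatrix}1&g\\0&\alpha\end{pmatrix},\qquad\hat B=\begin{pmatrix}1&0\\g&\beta\end{pmatrix}.
\]
Put $\gamma=g^2$. Taking the trace of $AB$, and rewriting \eqref{fricke}, we find
\[
\tau_{uv}=ab(1+\gamma+\alpha\beta),\qquad\gamma\big(\gamma+(1-\alpha)(1-\beta)\big)=V^2\alpha\beta.
\]
The second equation shows that either $\gamma=O(V^{-8})$ or $|\gamma|>\frac12$. The first shows that $\gamma$ is continuous on the line and tends to zero at infinity, because $\tau_{uv}/(\tau_u\tau_v)\to1$ there. So $\gamma=O(V^{-8})$ on the whole line, and
\begin{equation}\label{gamma}
\gamma=V^2\tau_{uv}^{-2}\big(1+O(V^{-4})\big).
\end{equation}

Let $\hat Z$ be the product of $n\geq0$ factors $\hat A,\hat B$ which corresponds to the word $z$. We claim that
\begin{equation}\label{cone}
\hat Z=\hat Z_{11}\begin{pmatrix}1&g\zeta'\\g\zeta&\zeta''\end{pmatrix}\qquad\text{with }\hat Z_{11}\neq0\text{ and }|\zeta|,|\zeta'|,|\zeta''|\leq2.
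\end{equation}
The matrices $\hat A$ and $\hat B$ send the column $(1,g\zeta)$ to $(1+\gamma\zeta,g\alpha\zeta)$ and $(1,g(1+\beta\zeta))$ respectively. By induction $|\zeta|\leq2$ and $|\hat Z_{11}|\geq(1-2|\gamma|)^n$. The same argument for rows gives $|\zeta'|\leq2$. Finally $\zeta''=\gamma\zeta\zeta'+\det\hat Z/\hat Z_{11}^2$, and $|\det\hat Z|\leq\max(|\alpha|,|\beta|)^n\leq|\hat Z_{11}|^2$. This proves \eqref{cone}.

Define $\chi_0=0$, $\chi_1=1$ and $\chi_{k+1}=\tau_{uv}\chi_k-\chi_{k-1}$. As $|\tau_{uv}|\geq2$, we have $\chi_k\neq0$ and $|\chi_{k-1}/\chi_k|\leq1$ for $k\geq1$. By the Cayley--Hamilton theorem $(AB)^k=\chi_kAB-\chi_{k-1}I$, and likewise for $BA$. Hence
\begin{equation}\label{ratio}
\frac{\tau_{\omega'}-\tau_\omega}{\tau_\omega}=\frac{\tr\big(\hat A(\hat B\hat A-\hat A\hat B)\hat B\hat Z\big)}{\tr(\hat A^2\hat B^2\hat Z)-\dfrac{\chi_{k-1}}{ab\,\chi_k}\tr(\hat A\hat B\hat Z)}.
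\end{equation}
Direct multiplication gives
\[
\hat A(\hat B\hat A-\hat A\hat B)\hat B=\begin{pmatrix}\gamma(1-\alpha-\beta+\gamma)&g\beta(1-\beta+\gamma)\\g\alpha(1-\alpha+\gamma)&\alpha\beta\gamma\end{pmatrix}.
\]
By \eqref{cone}, the numerator in \eqref{ratio} is $\gamma\hat Z_{11}(1+O(V^{-4}))$. Both $\hat A\hat B$ and $\hat A^2\hat B^2$ differ from $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ by $O(V^{-4})$, and $(ab)^{-1}=O(V^{-5})$, so the denominator is $\hat Z_{11}(1+O(V^{-4}))$. The lemma now follows from \eqref{gamma}.
\end{proof}

The main term $V^2\tau_{uv}^{-2}$ oscillates along the line, and the degree of $\tau_{uv}$ is unbounded. The following lemma shows that cancellation nevertheless costs only an absolute factor. Its proof uses the standard entropy bound for the value of a log-concave density at its mean.

\begin{lemma}\label{saddle}
Let $\tau$ be a real polynomial of degree at least two with only real roots, and let $c\in\RR$ satisfy $\tau'(c)=0\neq\tau(c)$. Then
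\[
\int_\RR\re\frac1{\tau(c+i\eta)^2}\,d\eta\geq\frac13\int_\RR\frac{d\eta}{|\tau(c+i\eta)|^2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\tau(c)=1$, so that $\tau(c+i\eta)=\prod_j(1-i\eta r_j)$ with $r_j$ real and nonzero, and $\sum_jr_j=0$. Put $\Sigma=\sum_jr_j^2$. Then $\tau(c+i\eta)^{-2}$ is the characteristic function of $Y=\sum_jr_j(Y_j+Y'_j)$, where the $Y_j,Y'_j$ are independent standard exponential variables. The variable $Y$ has mean zero and variance $2\Sigma$. Its density $\psi$ is continuous, and it is log-concave because convolution preserves log-concavity \cite{Ib}. By Jensen's inequality, and because the Gaussian maximises entropy for a given variance,
\[
\log\psi(0)\geq\int\psi\log\psi\geq-\tfrac12\log(4\pi e\Sigma).
\]
By Fourier inversion, the left-hand side in the lemma is $2\pi\psi(0)\geq\sqrt{\pi/(e\Sigma)}$. The integral on the right is at most $\int(1+\Sigma\eta^2)^{-1}d\eta=\pi/\sqrt\Sigma$. It remains to note that $\sqrt{\pi e}<3$.
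\end{proof}

Define
\[
I_V(uv):=\frac1{2\pi}\int_\RR\frac{V^2\,d\eta}{|\tau_{uv}(c+i\eta)|^2}.
\]
By \eqref{large} we have $0<I_V(uv)\leq8(4/V)^{2|uv|-3}$.

\begin{lemma}\label{chain}
There is an absolute constant $V_0\geq48$ such that, for $V\geq V_0$, every exchange at $(u,v)$ satisfies
\[
\tfrac14I_V(uv)\leq E_V(\omega)-E_V(\omega')\leq2I_V(uv).
\]
\end{lemma}

\begin{proof}
The matrix $H_\omega+c$ has exactly $|\omega|_1$ negative eigenvalues, so
\[
E_V(\omega)+c|\omega|_1=\tfrac12\big(\tr(H_\omega+c)-\tr|H_\omega+c|\big).
\]
The same holds for $\omega'$, and $\tr H_\omega=\tr H_{\omega'}$. For real $s,s'$ we have $\int_\RR\log|(s'+i\eta)/(s+i\eta)|\,d\eta=\pi(|s'|-|s|)$. Summing over the eigenvalues, as in Coulson's formula \cite{Co}, gives
\[
E_V(\omega)-E_V(\omega')=\frac1{2\pi}\int_\RR\log\left|\frac{\tau_{\omega'}(c+i\eta)}{\tau_\omega(c+i\eta)}\right|d\eta.
\]
By Lemma~\ref{pointwise} and \eqref{large}, the integrand is $\re(V^2\tau_{uv}^{-2})+O(V^{-4})\,V^2|\tau_{uv}|^{-2}$. By Lemma~\ref{saddle}, the right-hand side lies between $(\frac13-O(V^{-4}))I_V(uv)$ and $(1+O(V^{-4}))I_V(uv)$.
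\end{proof}

We now return to $\ZZ^d$.

\begin{proposition}\label{gain}
Let $U\geq dV_0$. For each $(u,v)\in\cP$ there is a number $\delta(uv)$ with
\[
0<\delta(uv)\leq8d(4d/U)^{2|uv|-3}
\]
such that every exchange at $(u,v)$ satisfies $\frac14\delta(uv)\leq\cE(\omega)-\cE(\omega')\leq2\delta(uv)$.
\end{proposition}

\begin{proof}
Let $\cE^{(1)}_V$ be the analogue of $\cE$ in dimension one with coupling $V$. Lemma~\ref{expansion} gives $\cE^{(1)}_V(\omega)=V|\omega|_1+\lim_nE_V(\omega^n)/n$, since only walks of length at least $n|\omega|$ can wind around the ring. We may pass from $\omega^n$ to $(\omega')^n$ by $n$ exchanges at $(u,v)$. Hence the bounds of Lemma~\ref{chain} also hold for $\cE^{(1)}_V(\omega)-\cE^{(1)}_V(\omega')$.

For $\theta\in(\RR/2\pi\ZZ)^d$ put $t(\theta)=|e^{i\theta_1}+\cdots+e^{i\theta_d}|$, and let $d\theta$ be normalised Haar measure. The map $x\mapsto x_1+\cdots+x_d$ projects closed walks in $\ZZ^d$ to closed walks in $\ZZ$, and for the configuration $\xi^\sharp$ the weight of a walk depends only on its projection. To lift a closed walk of length $2k$ we must assign an axis to each step, in such a way that each axis receives as many up steps as down steps. The number of ways to do so is $\int t^{2k}d\theta$. Since $t^{2k}U^{1-2k}=t\,(U/t)^{1-2k}$, it follows from \eqref{Phi} that
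\[
\cE(\omega)=\int t\,\cE^{(1)}_{U/t}(\omega)\,d\theta.
\]
Almost everywhere $0<t\leq d$, so that $U/t\geq V_0$. We may therefore take $\delta(uv):=\int t\,I_{U/t}(uv)\,d\theta$.
\end{proof}

\section{Study of the energy of balanced stripes}\label{s6}

In this section we assume that $U\geq dV_0$. The function $S$ plays the role of the function of the same name in \cite{HMST}, with convexity in place of concavity. It is continuous because $\Phi$ and $\rho\mapsto\lambda_\rho$ are continuous. Its other properties are collected in the following proposition, which we prove in three lemmas.

\begin{proposition}\label{S}
\begin{enumerate}[(i)]
\item Every shift-invariant probability measure $\lambda$ on $X$, of density $\rho$, satisfies $\int\Phi(\xi^\sharp)\,d\lambda\geq S(\rho)$, with equality only for $\lambda=\lambda_\rho$. The function $S$ is strictly convex on $[\frac13,\frac12]$.
\item For every $(u,v)\in\cP$,
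\[
S'_-(\varsigma(v))-S'_+(\varsigma(u))\leq C|uv|(4d/U)^{2|uv|-3}.
\]
Moreover $S'_+(\frac13)$ and $S'_-(\frac12)$ are both equal to $\mu_0+O(U^{-5})$.
\item At every rational $\rho\in(\frac13,\frac12)$ we have $S'_-(\rho)<S'_+(\rho)$.
\end{enumerate}
\end{proposition}

\begin{lemma}
Proposition~\ref{S}(i) holds.
\end{lemma}

\begin{proof}
By Lemma~\ref{algorithm}(iii), Proposition~\ref{gain} and Lemma~\ref{christoffel}(ii), the \emph{excess} $\cE(\omega)-|\omega|S(\varsigma(\omega))$ of any $\omega\in\cW$ is the sum of the gains from a sequence of exchanges. In particular it is non-negative. Since $X$ is a mixing subshift of finite type, its periodic measures are dense among its invariant measures \cite{Si}. So there are $\omega_n\in\cW$ with $\lambda[\omega_n]\to\lambda$, and the inequality follows by continuity.

Suppose that equality holds, so that the excess of $\omega_n$ divided by $|\omega_n|$ tends to zero. Fix $Q$, and let $\hat\omega_n$ be the word obtained from the initial part of the sequence of exchanges described in Lemma~\ref{algorithm}(iii). There are only finitely many pairs with $|uv|<Q$, so each of these exchanges gains at least some $\delta_Q>0$. Their number divided by $|\omega_n|$ therefore tends to zero, and Lemma~\ref{algorithm}(ii) gives $\lambda[\hat\omega_n]\to\lambda$.

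If $\hat\omega_n$ is a power of a Christoffel word, then $\lambda[\hat\omega_n]=\lambda_{\varsigma(\omega_n)}$. Otherwise it is made of both blocks of a pair with $|uv|\geq Q$. The longer block has length at least $Q/2$, so there are at most $4|\omega_n|/Q$ maximal runs of equal blocks. Hence the frequency in $\hat\omega_n$ of any word of length $\ell$ is within $4\ell/Q$ of a convex combination of its probabilities under $\lambda_{\varsigma(u)}$ and $\lambda_{\varsigma(v)}$. By Lemma~\ref{christoffel}(i), both $\varsigma(u)$ and $\varsigma(v)$ are within $2/Q$ of $\varsigma(\omega_n)$. Letting $n\to\infty$ and then $Q\to\infty$, we conclude that $\lambda=\lambda_\rho$.

Finally, a proper convex combination of two different measures $\lambda_{\rho_1},\lambda_{\rho_2}$ is not ergodic, so it is not of the form $\lambda_\rho$. Applying the strict inequality to it shows that $S$ is strictly convex.
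\end{proof}

For $(u,v)\in\cP$, Lemma~\ref{christoffel} shows that the chord of $S$ over $[\varsigma(u),\varsigma(v)]$ has slope
\[
\fm(u,v):=|u|\cE(v)-|v|\cE(u).
\]
We shall also use the fact that, by continuity of $\Phi$, any two words satisfy
\begin{equation}\label{add}
\lim_{n\to\infty}\cE(\omega_1^n\omega_2^n)/n=\cE(\omega_1)+\cE(\omega_2).
\end{equation}

\begin{lemma}
Proposition~\ref{S}(ii) holds.
\end{lemma}

\begin{proof}
Put $\Delta(u,v):=\cE(u)+\cE(v)-\cE(uv)$. Exactly $n-1$ exchanges at $(u,v)$ turn $u^nv^n$ into $(uv)^n$. So \eqref{add} and Proposition~\ref{gain} give $0<\Delta(u,v)\leq16d(4d/U)^{2|uv|-3}$. From the definitions,
\[
\fm(u,uv)=\fm(u,v)-|u|\Delta(u,v),\qquad\fm(uv,v)=\fm(u,v)+|v|\Delta(u,v).
\]
Since $S'_+(\varsigma(u))=\lim_n\fm(u,u^nv)$ and $S'_-(\varsigma(v))=\lim_n\fm(uv^n,v)$, we obtain
\begin{align*}
S'_-(\varsigma(v))-S'_+(\varsigma(u))&=\sum_{n\geq0}\big(|u|\Delta(u,u^nv)+|v|\Delta(uv^n,v)\big)\\
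&\leq32d\sum_{q\geq|uv|}q(4d/U)^{2q-3}.
\end{align*}
As $4d/U\leq1/12$, the first assertion follows.

On $[\frac13,\frac12]$ the stripes have no defects, so Lemma~\ref{fourth} gives $S(\rho)=e_0+\mu_0\rho+O(U^{-5})$. Hence $\fm(001,01)=\mu_0+O(U^{-5})$. This slope lies between $S'_+(\frac13)$ and $S'_-(\frac12)$, which differ by $O(U^{-7})$ by the first assertion.
\end{proof}

\begin{lemma}
Proposition~\ref{S}(iii) holds.
\end{lemma}

\begin{proof}
Write $\rho=\varsigma(s)$ with $s=uv$ and $(u,v)\in\cP$, and let $k\geq1$. The pairs $(us^k,s)$ and $(s,s^kv)$ belong to $\cP$. Written in the blocks $u,v$, the cyclic word $(us^k)^n(s^kv)^n$ contains $uu$ exactly $n$ times and $vv$ exactly $n$ times. So $n$ exchanges at $(u,v)$ turn it into $s^{n(2k+1)}$. By \eqref{add} and Proposition~\ref{gain},
\[
\fm(s,s^kv)-\fm(us^k,s)=|s|\big(\cE(us^k)+\cE(s^kv)-(2k+1)\cE(s)\big)\geq\tfrac14|s|\delta(s).
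\]
As $k\to\infty$ the left-hand side tends to $S'_+(\rho)-S'_-(\rho)$.
\end{proof}

\section{Proof of Theorem~\ref{technical}}\label{s7}

The stated properties of $S$ are contained in Proposition~\ref{S}.

\medskip\noindent\textbf{1. The cost of defects.}
Let $\mu\in[S'_+(\frac13),S'_-(\frac12)]$, and define
\[
G(w):=\Psi(w)-(\mu-\mu_0)w(0).
\]
By Proposition~\ref{S}(ii) we have $|\mu-\mu_0|\leq CU^{-5}$. If $w$ and $w'$ agree on $\{|x|_1\leq n\}$, then
\[
|G(w)-G(w')|\leq2U\sum_{k>\max(n,2)}(4d/U)^{2k}\leq CU^{-5}2^{-n}.
\]
Also $|G|\leq CU^{-5}$. So Lemma~\ref{compare} applies with $K=CU^{-5}$. For large $U$, Lemmas~\ref{fourth} and~\ref{compare} give
\[
e(\nu)-\mu\rho(\nu)\geq e_0+\frac{D(\nu)}{U^3}+\int G\,d\nu\geq e_0+g_*+\left(\frac1{U^3}-\frac C{U^5}\right)D(\nu).
\]
The stripes generated by a word $\omega\in\cW$ have no defects, so Lemma~\ref{fourth} and Proposition~\ref{S}(i) show that
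\[
e_0+\int g\,d\lambda[\omega]=\frac{\cE(\omega)}{|\omega|}-\mu\varsigma(\omega)\geq\min_{1/3\leq\rho\leq1/2}\big(S(\rho)-\mu\rho\big).
\]
Thus $e_0+g_*$ is at least this minimum. The constant $C$ depends only on $d$, so \eqref{stability} holds once $U^2\geq2C$.

\medskip\noindent\textbf{2. States without defects.}
Suppose that $D(\nu)=0$. Almost every $w$ then has no defect anywhere, and its row belongs to $X$. In Lemma~\ref{rigid}, one of the finitely many vectors $\sigma$ serves for arbitrarily large $n$. So $w$ belongs to one of the translation-invariant sets
\[
Y_\sigma:=\{x\mapsto\xi(\sigma\cdot x)\colon\xi\in X\}.
\]
We may therefore write $\nu=\sum_\sigma p_\sigma\nu^\sigma$, where $\nu^\sigma$ is a state carried by $Y_\sigma$. Each $\nu^\sigma$ is determined by the law $\lambda^\sigma$ of its row, which is a shift-invariant measure on $X$.

The measure $\lambda=\sum_\sigma p_\sigma\lambda^\sigma$ has density $\rho=\rho(\nu)$, which must lie in $[\frac13,\frac12]$. Reflection invariance gives $e(\nu)=\int\Phi(\xi^\sharp)\,d\lambda$. By Proposition~\ref{S}(i) we have $e(\nu)\geq S(\rho)$, with equality exactly when $\lambda=\lambda_\rho$. Since $\lambda_\rho$ is ergodic, this happens exactly when $\lambda^\sigma=\lambda_\rho$, that is $\nu^\sigma=\nu_{\rho,\sigma}$, for every $\sigma$ with $p_\sigma>0$. \qed

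\section{Proofs of Theorems~\ref{main} and~\ref{stair}}\label{s8}

Choose $U_0(d)\geq dV_0$ so large that, for all $U\geq U_0(d)$, Theorem~\ref{technical} holds and $S'_-(\frac12)<0$. The second requirement can be met by Proposition~\ref{S}(ii).

\begin{proof}[Proof of Theorem~\ref{main}]
The map $w\mapsto1-w$ preserves $e$ and takes $\nu_{\rho,\sigma}$ to $\nu_{1-\rho,\sigma}$, so we may assume that $\rho\leq\frac12$. Choose $\mu\in[S'_+(\frac13),S'_-(\frac12)]$ such that the minimum in \eqref{stability} is attained at $\rho$. Then every state $\nu$ of density $\rho$ satisfies
\[
e(\nu)\geq S(\rho)+\frac{D(\nu)}{2U^3}.
\]
The states $\nu_{\rho,\sigma}$ have energy $S(\rho)$, so this is the least energy at density $\rho$, and every ground state has $D(\nu)=0$. The last part of Theorem~\ref{technical} now identifies the ground states.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stair}]
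We have $S(1-\rho)=S(\rho)$ and $S'_-(\frac12)<0$. So $S$ is strictly convex on $[\frac13,\frac23]$ and has a corner at $\frac12$. Put $\mu_1:=-S'_+(\frac13)=2d/U+O(U^{-3})$. For $|\mu|<\mu_1$, let $\fr(\mu)$ be the unique minimiser of $S(\rho)-\mu\rho$ on $[\frac13,\frac23]$. It is an interior point, and for $\rho\in(\frac13,\frac23)$,
\[
\fr^{-1}(\rho)=[S'_-(\rho),S'_+(\rho)].
\]
The function $\fr$ is non-decreasing and onto $(\frac13,\frac23)$, and hence continuous.

Because $e$ is affine, the least energy at density $\rho$ is a convex function on $[0,1]$. By Theorem~\ref{main} it agrees with $S$ on $[\frac13,\frac23]$. Therefore $\fr(\mu)$ is also the unique optimal density in the whole of $[0,1]$. This proves the first assertion.

The rational case of (i) follows from Proposition~\ref{S}(iii) and symmetry. For $Q\geq3$, Lemma~\ref{christoffel}(iii) places each irrational $\rho\in(\frac13,\frac12)$ inside one of at most $Q^2$ intervals $(\varsigma(u),\varsigma(v))$ with $|uv|>Q$. Then
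\[
\fr^{-1}(\rho)\subset[S'_+(\varsigma(u)),S'_-(\varsigma(v))],
\]
and by Proposition~\ref{S}(ii) the interval on the right has length at most $C2^{-Q}$. Letting $Q\to\infty$ proves the irrational case of (i). By symmetry, the set in (ii) is covered by $2Q^2$ intervals of length at most $C2^{-Q}$. Since $Q^22^{-sQ}\to0$ for every $s>0$, this proves (ii).

For $n\geq3$ the fractions $F_{n-2}/F_n$ and $F_{n-1}/F_{n+1}$ are, in some order, the densities of a pair in $\cP$ with $|uv|=F_{n+2}$, and they lie on either side of $(3-\sqrt5)/2$. As in \cite[\S8]{HMST}, the identity $F_nF_{n-1}-F_{n+1}F_{n-2}=(-1)^n$ shows that the corresponding chord of $S$ has slope $(-1)^n(F_n\cE_{n+1}-F_{n+1}\cE_n)$. By Proposition~\ref{S}(ii), this differs from $\mu_*=S'((3-\sqrt5)/2)$ by at most $CF_{n+2}(4d/U)^{2F_{n+2}-3}$. This proves (iii).
\end{proof}

\begin{remark}\label{sharp}
The interval in Theorem~\ref{main} is the largest possible. Fix $0<\rho<\frac13$. In the notation of \eqref{Phi2}, the state $\nu_{\rho,\sigma}$ has $D_1=P=0$ and $P'=\binom d2\rho$. Keeping each ion of $\nu_{1/3,\sigma}$ independently with probability $3\rho$ gives a state of the same density with $D_1=P=0$ and $P'=3\binom d2\rho^2$. Its energy is lower by $16\binom d2\rho(1-3\rho)U^{-3}+O(U^{-5})$. So $\nu_{\rho,\sigma}$ is not a ground state when $U$ is large.
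\end{remark}

\begin{remark}
Theorem~\ref{main} also describes minimisers on large tori. Let $w_L$ minimise $E$ among configurations of $N_L$ ions, where $N_L/L^d\to\rho\in[\frac13,\frac23]$. As a competitor we may restrict a typical configuration of $\nu_{\rho,\sigma}$ to a box and change $o(L^d)$ sites. By \eqref{thermo}, every weak-* limit of the translation averages of $w_L$ has energy at most $S(\rho)$. It is therefore a convex combination of the states $\nu_{\rho,\sigma}$.
\end{remark}

\section{Further questions}\label{s9}

\noindent\textbf{1.} \textsl{For $d=2$, is there a staircase between the densities $1/4$ and $1/3$?} The ions there fill lines of a different slope \cite{Ke1}. The associated chain has hopping of range two, so its transfer matrices are $4\times4$ and we have no substitute for \eqref{fricke}.

\medskip\noindent\textbf{2.} \textsl{Can one take $U_0(d)=4d$?} This is the coupling at which the two groups of eigenvalues of $h_w$ separate for every $w$. Our constants are effective, but we have not computed them.

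\medskip\noindent\textbf{3.} \textsl{How much of the staircase survives at positive temperature?} Our estimate for the cost of a local defect is uniform in the density, whereas the gain from an exchange decays exponentially with $|uv|$. It would be especially interesting to know whether quasiperiodic Gibbs states exist when $d\geq3$.

\begin{thebibliography}{99}

\bibitem{BB} P.~Bak and R.~Bruinsma, \emph{One-dimensional Ising model and the complete devil's staircase}, Phys. Rev. Lett. \textbf{49} (1982), 249--251.

\bibitem{BIST} J.~Bellissard, B.~Iochum, E.~Scoppola and D.~Testard, \emph{Spectral properties of one dimensional quasi-crystals}, Comm. Math. Phys. \textbf{125} (1989), 527--543.

\bibitem{BLRS} J.~Berstel, A.~Lauve, C.~Reutenauer and F.~Saliola, \emph{Combinatorics on words: Christoffel words and repetitions in words}, CRM Monograph Series 27, Amer. Math. Soc., 2009.

\bibitem{BTV} V.~D.~Blondel, J.~Theys and A.~A.~Vladimirov, \emph{An elementary counterexample to the finiteness conjecture}, SIAM J. Matrix Anal. Appl. \textbf{24} (2003), 963--970.

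\bibitem{BS} U.~Brandt and R.~Schmidt, \emph{Exact results for the distribution of the $f$-level ground state occupation in the spinless Falicov--Kimball model}, Z. Phys. B \textbf{63} (1986), 45--53.

\bibitem{Co} C.~A.~Coulson, \emph{On the calculation of the energy in unsaturated hydrocarbon molecules}, Proc. Cambridge Philos. Soc. \textbf{36} (1940), 201--203.

\bibitem{FK} L.~M.~Falicov and J.~C.~Kimball, \emph{Simple model for semiconductor-metal transitions: SmB$_6$ and transition-metal oxides}, Phys. Rev. Lett. \textbf{22} (1969), 997--999.

\bibitem{Gr} C.~Gruber, \emph{Falicov--Kimball models: a partial review of the ground states problem}, arXiv:cond-mat/9811299.

\bibitem{GJL} C.~Gruber, J.~J\c{e}drzejewski and P.~Lemberger, \emph{Ground states of the spinless Falicov--Kimball model. II}, J. Stat. Phys. \textbf{66} (1992), 913--938.

\bibitem{GU} C.~Gruber and D.~Ueltschi, \emph{The Falicov--Kimball model}, arXiv:math-ph/0502041.

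\bibitem{HK} K.~Haller and T.~Kennedy, \emph{Periodic ground states in the neutral Falicov--Kimball model in two dimensions}, J. Stat. Phys. \textbf{102} (2001), 15--34.

\bibitem{HMST} K.~G.~Hare, I.~D.~Morris, N.~Sidorov and J.~Theys, \emph{An explicit counterexample to the Lagarias--Wang finiteness conjecture}, Adv. Math. \textbf{226} (2011), 4667--4701.

\bibitem{Hu} J.~Hubbard, \emph{Generalized Wigner lattices in one dimension and some applications to tetracyanoquinodimethane (TCNQ) salts}, Phys. Rev. B \textbf{17} (1978), 494--505.

\bibitem{Ib} I.~A.~Ibragimov, \emph{On the composition of unimodal distributions}, Theory Probab. Appl. \textbf{1} (1956), 255--260.

\bibitem{Ke1} T.~Kennedy, \emph{Some rigorous results on the ground states of the Falicov--Kimball model}, Rev. Math. Phys. \textbf{6} (1994), 901--925.

\bibitem{Ke2} T.~Kennedy, \emph{Phase separation in the neutral Falicov--Kimball model}, J. Stat. Phys. \textbf{91} (1998), 829--843.

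\bibitem{KL} T.~Kennedy and E.~H.~Lieb, \emph{An itinerant electron model with crystalline or magnetic long range order}, Physica A \textbf{138} (1986), 320--358.

\bibitem{Le} P.~Lemberger, \emph{Segregation in the Falicov--Kimball model}, J. Phys. A \textbf{25} (1992), 715--733.

\bibitem{MHY} C.~Micheletti, A.~B.~Harris and J.~M.~Yeomans, \emph{A complete devil's staircase in the Falicov--Kimball model}, J. Phys. A \textbf{30} (1997), L711--L717.

\bibitem{Si} K.~Sigmund, \emph{On dynamical systems with the specification property}, Trans. Amer. Math. Soc. \textbf{190} (1974), 285--299.

\bibitem{Te} G.~Teschl, \emph{Jacobi operators and completely integrable nonlinear lattices}, Math. Surveys Monogr. 72, Amer. Math. Soc., 2000.

\end{thebibliography}

\end{document}
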